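\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mom}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
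\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Curl and the delocalisation of light\\ in impedance-matched media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove dynamical delocalisation for a class of random Maxwell operators in
$\R^3$, at all nonzero frequencies and for disorder of any strength. The class
consists of all bounded, uniformly positive media whose permittivity equals
their permeability. Such a medium has no spectral gaps. In every frequency
window, the time-averaged moment of order $p>3$ of the position grows at least
like $T^{p/3}$. If the medium is stationary, the mean square displacement tends
to infinity. For general media we deduce that the ratio of the edges of a
spectral gap is at most the impedance contrast. The proofs rest on a Fredholm
index carried by the positive spectrum of curl.

\medskip
\noindent{\bf 2020 MSC classes:} primary 82B44; secondary 35P05, 35Q61, 47A53,
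47B80, 78A48.
\end{abstract}

\tableofcontents

\section{Main results}
\label{sec:main}

Fix $\Lambda\ge1$. A \emph{medium} is a pair $(\eps,\mu)$ of measurable
functions on $\R^3$ with values in real symmetric $3\times3$ matrices, such that
$\Lambda^{-1}\le\eps,\mu\le\Lambda$. In $\HH:=L^2(\R^3;\C^6)$ put
\begin{equation}
\label{eq:M}
M:=W^{-1/2}RW^{-1/2},\qquad
W:=\begin{pmatrix}\eps&0\\0&\mu\end{pmatrix},\qquad
R:=\begin{pmatrix}0&i\curl\\-i\curl&0\end{pmatrix}.
\end{equation}
The operator $R$ is self-adjoint on its maximal domain $\mathcal D(R)$, so $M$
is self-adjoint on $W^{1/2}\mathcal D(R)$. Maxwell's equations read
$i\partial_t\Psi=M\Psi$ with $\Psi=(\eps^{1/2}E,\mu^{1/2}H)$, and $|\Psi|^2/2$
is the energy density.

The question whether disorder can stop the propagation of light in three
dimensions goes back to Anderson \cite{anderson} and John \cite{john}. It has
proved delicate both experimentally and numerically
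\cite{skipetrov-page,skipetrov-sokolov,yamilov}. The mathematical results
concern localisation. Periodic media can have spectral gaps \cite{filonov}, and
near the edge of a gap suitable random perturbations produce localised states,
as shown by Figotin and Klein \cite{figotin-klein}. Klein and Koines
\cite{klein-koines2} proved that in this regime all moments of the position stay
bounded in time.

The opposite problem is to prove \emph{delocalisation} at a nonzero frequency.
Leaving aside degenerate cases such as layered media, we know of no random
Maxwell operator in $\R^3$ for which this has been done. We solve this problem,
in its dynamical form, for all media of the following kind.

\begin{definition}
\label{def:matched}
The \emph{mismatch} of a medium is $\delta:=\|\eps-\mu\|_{L^\infty}$. The medium
is \emph{matched} if $\delta=0$.
\end{definition}

Every medium of constant impedance is covered by this definition: if
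$\mu=Z^2\eps$ with a constant $Z>0$, then $(\eps,\mu)$ and $(Z\eps,Z\eps)$ define
the same operator. The refractive index of a matched medium may be
discontinuous, anisotropic and of arbitrarily high contrast.

Our first result concerns the spectrum as a set. Periodicity is not assumed.

\begin{theorem}
\label{thm:gaps}
\leavevmode
\begin{enumerate}[(a)]
\item In a matched medium the spectrum of $M$ is $\R$.
\item Suppose that $a\eps\le\mu\le b\eps$ with constants $0<a\le b$. If the
interval $(\lambda_1,\lambda_2)\subset(0,\infty)$ does not meet the spectrum of
$M$, then $\lambda_2\le\sqrt{b/a}\,\lambda_1$.
\end{enumerate}
\end{theorem}

In particular, the Bethe--Sommerfeld property (finiteness of the number of gaps)
holds for all periodic matched media. For this problem in the Maxwell setting see
\cite{kuchment}, and \cite{vorobets} for a class of separable media.

\medskip

We now turn to transport. A \emph{random medium} is a jointly measurable family
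of media on a probability space, all with the same $\Lambda$. Its mismatch
$\delta$ is the essential supremum of the mismatches of its realisations. It is
\emph{stationary} if its law is invariant under translations by $\Z^3$. A single
medium counts as a random medium on a one-point space.

For $x\in\Z^3$ let $\chi_x$ be the indicator of $x+[0,1)^3$. We write
$\|\cdot\|_p$ for the Schatten norms.

\begin{definition}
\label{def:moments}
A \emph{frequency filter} is a real function $\varphi\in C_c^\infty(0,\infty)$
which is not identically zero. Given a filter and $p,T>0$, we put
\begin{align}
\label{eq:w}
w_T(x,y)&:=\frac1T\int_0^T\|\chi_y\,e^{-itM}\varphi(M)\,\chi_x\|_2^2\,\dr t,\\
\label{eq:moment}
\mom_p(T)&:=\sup_{x\in\Z^3}\ \sum_{y\in\Z^3}|x-y|^p\ \E\,w_T(x,y).
\end{align}
\end{definition}

For a stationary medium the sum in \eqref{eq:moment} does not depend on $x$, and
$\mom_p$ is the usual disorder- and time-averaged moment. Strong dynamical
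localisation on the support of $\varphi$ would make every $\mom_p$ bounded. The
next two theorems are our main results.

\begin{theorem}
\label{thm:moments}
Let $\varphi$ be a frequency filter and let $p>2$, $p\ne3$. There exist
$c,T_0>0$, depending only on $\Lambda$, $\varphi$ and $p$, such that every random
medium satisfies
\begin{equation}
\label{eq:main}
\mom_p(T)\ge c\,T^{\min\{p/3,\;p-2\}}
\qquad\text{whenever}\quad T\ge T_0\quad\text{and}\quad \delta T\le c .
\end{equation}
In particular, in a matched medium this bound holds for all $T\ge T_0$.
\end{theorem}

\begin{theorem}
\label{thm:second}
In a stationary matched medium, $\mom_2(T)\to\infty$ as $T\to\infty$ for every
frequency filter.
\end{theorem}

\begin{example}
Take $\eps=\mu=\sum_x n_x\chi_x\operatorname{I}$, where the $n_x$ are
independent and identically distributed in $[\Lambda^{-1},\Lambda]$. This random
chessboard is dynamically delocalised in every frequency window, whatever the
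distribution and however large $\Lambda$ is.
\end{example}

For nearly matched media, Theorem~\ref{thm:moments} shows that the localisation
length $\sup_T\mom_p(T)^{1/p}$, $p>3$, is at least of order $\delta^{-1/3}$ as
$\delta\to0$.

One may ask whether these averages are driven by exceptional realisations.
Almost sure localisation bounds are usually stated with a prefactor that grows
polynomially in the starting point. Such a bound fails for \emph{every} matched
medium.

\begin{theorem}
\label{thm:single}
Fix a matched medium and a frequency filter. There is no $\alpha\ge0$ for which
estimates
\begin{equation}
\label{eq:semi}
\sup_{t\ge0}\|\chi_y\,e^{-itM}\varphi(M)\,\chi_x\|_2
\le C_N\langle x\rangle^{\alpha}\langle x-y\rangle^{-N},\qquad x,y\in\Z^3,
\end{equation}
hold for all $N$.
\end{theorem}

Several ideas that we use come from earlier work.
\begin{enumerate}
\item Matched media conserve helicity, that is, $M$ splits into a weighted curl
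and its negative. This is classical in optics \cite{birula,fernandez}. It is also
well known that the eigenbundles of the symbol of curl for the nonzero
eigenvalues are topologically nontrivial, see for instance \cite{obstructions}.
\item That a Fredholm index obstructs localisation comes from the theory of the
quantum Hall effect \cite{ass,bes}. Germinet, Klein and Schenker \cite{gks}
turned it into a transport bound for random Landau Hamiltonians in the plane,
near at least one energy in each Landau band. We use the odd-dimensional index
pairing, which Prodan and Schulz-Baldes \cite{psb1,psb2} developed for disordered
lattice models and their boundary states.
\item For Dirac-type operators on large manifolds, an index of this kind fills
all spectral gaps \cite{roe}. In physics, an unpaired Dirac cone is expected to
resist localisation \cite{nomura}.
\end{enumerate}
What we add is twofold. First, we show that the index survives for curl, which
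is not elliptic, with merely measurable coefficients and in arbitrarily narrow
frequency windows. Second, we use about $T$ windows of width $1/T$ at once. This
yields the exponent $p/3$, the one that Guarneri's bound \cite{guarneri,last}
gives for absolutely continuous spectrum in dimension three. The argument needs
no independence, Wegner estimate or multiscale analysis.

\begin{remark}
We do not prove that $M$ has continuous spectrum, and we do not prove
delocalisation for nonmagnetic media, where $\mu=\operatorname{I}$. See
Section~\ref{sec:challenges}.
\end{remark}

\subsection*{Structure of the paper}
\addcontentsline{toc}{subsection}{Structure of the paper}

Section~\ref{sec:operator} lists the properties of $M$ that we need; their proofs
are in Appendix~\ref{app}. In Section~\ref{sec:commutators} we bound a certain
commutator from above in terms of transport. In Section~\ref{sec:index} we bound
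it from below by computing an index, and prove Theorem~\ref{thm:gaps}.
Section~\ref{sec:transport} compares the two bounds and proves
Theorems~\ref{thm:moments}, \ref{thm:second} and~\ref{thm:single}.
Section~\ref{sec:challenges} describes the limits of the method.

\subsection*{Notation}
\addcontentsline{toc}{subsection}{Notation}

\begin{center}
\begin{tabular}{ll}
\hline
\textbf{Symbol}&\textbf{Description}\\
\hline
$\|\cdot\|$, $\|\cdot\|_p$&Operator (or $L^2$) norm, Schatten norm\\
$\langle x\rangle$&$(1+|x|^2)^{1/2}$\\
$\one_X$, $\chi_x$&Indicator of a set $X$, of the cube $x+[0,1)^3$\\
$\curl_\eps$&Weighted curl \eqref{eq:split}\\
$\sigma=(\sigma_1,\sigma_2,\sigma_3)$&Pauli matrices\\
$F$, $\Pi$&The involution \eqref{eq:F} and the projection $(1+F)/2$\\
$\WW_L$, $\theta_Q$&Pairs of dyadic cubes and their weights,
Definition~\ref{def:whitney}\\
$C$, $c$&Positive constants, which may change from line to line\\
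\hline
\end{tabular}
\end{center}

\section{The Maxwell operator}
\label{sec:operator}

In a matched medium, the pointwise unitary map
$(\Psi_1,\Psi_2)\mapsto2^{-1/2}(\Psi_1+i\Psi_2,\Psi_1-i\Psi_2)$ gives
\begin{equation}
\label{eq:split}
M\cong\curl_\eps\oplus(-\curl_\eps),\qquad
\curl_\eps:=\eps^{-1/2}\curl\,\eps^{-1/2}\quad\text{in }L^2(\R^3;\C^3).
\end{equation}
Geometrically, $\curl_\eps$ is unitarily equivalent to the operator $*\dr$ on
1-forms for the Riemannian metric $(\det\eps)\,\eps^{-1}$.

The following facts hold in every medium. Estimates of this type are standard for
classical wave operators, compare \cite{klein-koines1}.

\begin{theorem}
\label{thm:basic}
Let $v\in C_c^\infty(0,\infty)$.
\begin{enumerate}[(a)]
\item The spectrum of $M$ is symmetric about zero. If $v$ is real, then
$\|\chi_ye^{-itM}v(M)\chi_x\|_2$ is an even function of $t$.
\item $\|v(M)\chi_x\|_2\le C$, where $C=C(\Lambda,v)$.
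\item For every $N$ there is $C=C(\Lambda,v,N)$ such that
\[
\|\chi_ye^{-itM}v(M)\chi_x\|_2\le C\langle x-y\rangle^{-N}
\qquad\text{if}\quad|x-y|\ge2\Lambda|t| .
\]
\item Suppose that $v$ is supported in a compact interval $J$, and that
$\|v^{(k)}\|_{L^1}\le KT^{k-1}$ for $k=0,1,2,3$, where $T\ge1$. Then any two
media satisfy
\[
\|v(M)-v(M')\|\le C(\Lambda,J)\,KT\,\|W-W'\|_{L^\infty}.
\]
\end{enumerate}
\end{theorem}

\section{Commutators with the direction of the position}
\label{sec:commutators}

We tensor $\HH$ with an auxiliary space $\C^2$, on which $M$ acts trivially. Let
$F$ be multiplication by the matrix
\begin{equation}
\label{eq:F}
F(r):=\frac{\sigma\cdot r}{|r|},\qquad r\in\R^3\setminus\{0\},
\end{equation}
acting on the auxiliary factor. Then $F=F^*$ and $F^2=1$. We use the same letter
for the corresponding operator in $L^2(\R^3;\C^3)\otimes\C^2$.

\begin{definition}
\label{def:whitney}
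Let $L$ run over $1,2,4,\dots$. The \emph{dyadic cubes} of side $L$ are the sets
$L(n+[0,1)^3)$, $n\in\Z^3$. Two of them are \emph{neighbours} if their closures
meet. The \emph{parent} of such a cube is the dyadic cube of side $2L$ containing
it. We denote by $\WW_L$ the set of pairs $(Q,Q')$ of dyadic cubes of side $L$
whose parents are neighbours and which, if $L\ge2$, are not neighbours
themselves. Finally, $\theta_Q:=(1+\dist(0,Q)/L)^{-1}$.
\end{definition}

The products $Q\times Q'$, over all $L$ and all $(Q,Q')\in\WW_L$, form a
partition of $\R^3\times\R^3$. If $(Q,Q')\in\WW_L$, then $Q'=Q+Lm$ with
$m\in\{-3,\dots,3\}^3$, and $\dist(Q,Q')\ge L$ when $L\ge2$. Uniformly in $L$,
\begin{equation}
\label{eq:weights}
\sum_{(Q,Q')\in\WW_L}\theta_Q^{\,s}\le C_s\qquad\text{for every }s>3 .
\end{equation}

\begin{lemma}
\label{lem:commutator}
For every bounded operator $A$ in $\HH$,
\begin{equation}
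\label{eq:commutator}
\|[F,A]\|_4\le C\,\|A\|^{1/2}\sum_L
\Bigl(\sum_{(Q,Q')\in\WW_L}\theta_Q^4\,\|\one_{Q'}A\one_Q\|_2^2\Bigr)^{1/4},
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $(Q,Q')\in\WW_L$, put $B:=\one_{Q'}A\one_Q$, and let $F_Q$ be the value of
$F$ at the centre of $Q$. Since $\|F(r)-F(r')\|\le\min\{2,\,2|r-r'|/|r|\}$, we
have $\|F(r)-F_Q\|\le C\theta_Q$ on $Q\cup Q'$. The constant matrix $F_Q$
commutes with $B$, so $[F,B]=[F-F_Q,B]$. Hence
\[
\|[F,B]\|_4^4\le C\theta_Q^4\|B\|_4^4\le C\theta_Q^4\|A\|^2\|B\|_2^2 .
\]
Fix $L$ and $m$. The operators $[F,B]$ with $Q'=Q+Lm$ have mutually orthogonal
initial spaces and mutually orthogonal ranges, so the fourth powers of their
norms $\|\cdot\|_4$ add up. Now apply the triangle inequality in $m$ and $L$. If
the right-hand side of \eqref{eq:commutator} is finite, the resulting series
converges in $\|\cdot\|_4$. Its sum has the same blocks $\chi_y(\cdot)\chi_x$ as
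$[F,A]$, and therefore equals $[F,A]$.
\end{proof}

\begin{corollary}
\label{cor:compact}
For $v\in C_c^\infty(0,\infty)$ the operator $[F,v(M)]$ is compact.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:basic}(c) with $t=0$ gives
$\|\one_{Q'}v(M)\one_Q\|_2^2\le CL^{-1}$ on $\WW_L$. Apply
\eqref{eq:commutator} and \eqref{eq:weights}.
\end{proof}

\section{The index of the positive spectrum of curl}
\label{sec:index}

\begin{definition}
A function $v\in C_c^\infty(0,\infty)$ is a \emph{loop function} if $1+v$ has no
zeros and the closed curve $1+v$ has winding number one about the origin.
\end{definition}

Every nonempty open interval in $(0,\infty)$ supports a loop function, for
instance $e^{2\pi ig}-1$, where $g$ is smooth and rises from $0$ to $1$ inside the
interval. Put $\Pi:=(1+F)/2$.

\begin{theorem}
\label{thm:index}
For every matched medium and every loop function $v$, the operator
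\[
S_\eps:=1+\Pi\,v(\curl_\eps)\,\Pi\qquad\text{in }L^2(\R^3;\C^3)\otimes\C^2
\]
is Fredholm, and its index has absolute value $2$.
\end{theorem}

\begin{proof}
\textbf{Step 1: reduction to the vacuum.}
Let $\tilde v:=(1+v)^{-1}-1\in C_c^\infty(0,\infty)$. By
Corollary~\ref{cor:compact} and \eqref{eq:split}, $\Pi$ commutes with
$v(\curl_\eps)$ and $\tilde v(\curl_\eps)$ modulo compact operators. Hence
$1+\Pi\tilde v(\curl_\eps)\Pi$ inverts $S_\eps$ modulo compact operators, and
$S_\eps$ is Fredholm. By Theorem~\ref{thm:basic}(d), $S_\eps$ is norm-continuous
along the path $(1-s)\eps+s\operatorname{I}$, $0\le s\le1$. We may therefore
assume that $\eps=\operatorname{I}$.

\medskip
\textbf{Step 2: separation of variables.}
We pass to Fourier space and write $\xi=\rho\omega$ with $\rho>0$,
$\omega\in\mathbb S^2$. Curl becomes multiplication by $i\xi\times$, whose
eigenvalues are $0$ and $\pm\rho$. Its positive spectral projection has the
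symbol
\[
P_+(\omega)=\tfrac12\bigl(\operatorname{I}-\omega\omega^T+i\,\omega\times\bigr),
\]
see \cite{lerner}, or \cite{cv} for the Riemannian version. Thus $v(\curl)$
becomes multiplication by $V:=v(\rho)P_+(\omega)$. The operator $F$ becomes
$\sgn D$, where $D:=i\sigma\cdot\nabla_\xi$.

The group $SU(2)$ acts on $\xi$ and on $\C^3$ by rotations, and on $\C^2$ in the
standard way. This action commutes with $V$ and $D$. Let $\mathcal E_j$,
$j=\frac12,\frac32,\dots$, be the isotypic component of spin $j$ in
$L^2(\mathbb S^2;\C^3\otimes\C^2)$. It is finite-dimensional and consists of
smooth functions. After multiplying functions by $\rho$, our Hilbert space
becomes $\bigoplus_jL^2(0,\infty)\otimes\mathcal E_j$. The operator
$S_{\operatorname{I}}$ is Fredholm and preserves each summand, so its index is
the sum of the indices of its restrictions.

Fix $j$. The operators $P_+$ and $\Sigma:=\sigma\cdot\omega$ act in
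$\mathcal E_j$ and commute. On $C_c^\infty(0,\infty)\otimes\mathcal E_j$ we have
\[
D=i\Sigma\,\partial_\rho+\rho^{-1}B_j
\]
for some endomorphism $B_j$ of $\mathcal E_j$.

\medskip
\textbf{Step 3: comparison with an operator on the line.}
Let $D_0:=i\Sigma\partial_\rho$ in $L^2(\R)\otimes\mathcal E_j$, and let
$\Pi_0:=(1+\sgn D_0)/2$. We regard $L^2(0,\infty)$ as a subspace of $L^2(\R)$ and
extend $\Pi$ and $V$ by zero. We claim that
\begin{equation}
\label{eq:claim}
\Pi V\Pi-\Pi_0V\Pi_0\quad\text{is compact in }L^2(\R)\otimes\mathcal E_j .
\end{equation}

Choose a real $\eta\in C_c^\infty(0,\infty)$ equal to $1$ near the support of
$v$. Multiplication by $\eta$ maps the domain of $D_0$ into that of $D$, and
$G:=D\eta-\eta D_0$ is multiplication by a bounded matrix function of compact
support. For $z\notin\R$,
\[
(D-z)^{-1}\eta-\eta(D_0-z)^{-1}=-(D-z)^{-1}G(D_0-z)^{-1}.
\]
By Rellich's theorem this operator is compact, and its norm is at most
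$C|\operatorname{Im}z|^{-2}$. The formula
\[
f(\lambda):=\frac{\lambda}{\sqrt{1+\lambda^2}}
=\frac1\pi\int_0^\infty\sum_\pm\bigl(\lambda\pm i\sqrt{1+s^2}\bigr)^{-1}\dr s
\]
now shows that $f(D)\eta-\eta f(D_0)$ is compact. The function $\sgn-f$ is
bounded and vanishes at infinity, so $(\sgn-f)(D)\,\eta$ and
$\eta\,(\sgn-f)(D_0)$ are compact too, again by Rellich's theorem. Hence
$\Pi\eta-\eta\Pi_0$ is compact.

Next, $(1-\eta)\Pi_0V$ is Hilbert--Schmidt, because the integral kernel of
$\Pi_0$ is $O(|\rho-\rho'|^{-1})$ off the diagonal. Since $V=\eta V$, it follows
that $(\Pi-\Pi_0)V$ is compact. The same holds with $V^*$ in place of $V$, so
$V(\Pi-\Pi_0)$ is compact. This proves \eqref{eq:claim}.

\medskip
\textbf{Step 4: counting.}
Put
\[
d_j^\pm:=\dim\bigl(\mathcal E_j\cap\operatorname{ran}P_+\cap\ker(\Sigma\mp1)\bigr).
\]
Diagonalise $P_+$ and $\Sigma$ in $\mathcal E_j$. Then $1+\Pi_0V\Pi_0$ is a
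direct sum of identity operators and scalar Toeplitz operators with symbol $1+v$.
Of the latter, $d_j^+$ act in one Hardy space of the line and $d_j^-$ in the
other. By the Gohberg--Krein theorem, such an operator has index minus the
winding number of its symbol in the Hardy space of the upper half-plane, and plus
the winding number in that of the lower half-plane. The $j$th summand therefore
contributes $\pm(d_j^+-d_j^-)$, with a sign that does not depend on $j$.

The space $\operatorname{ran}P_+\cap\ker(\Sigma\mp1)$ consists of the sections of
a homogeneous line bundle over $\mathbb S^2$. At $\omega=(0,0,1)$ its fibre is
$\C\,(1,i,0)\otimes\ker(\sigma_3\mp1)$, on which rotations about the third axis
act with weight $1\pm\frac12$. By Frobenius reciprocity, the representation of
spin $j$ occurs once among these sections if $j\ge1\pm\frac12$, and does not
occur otherwise. Hence
\[
d_j^+=d_j^-=2j+1\quad\text{for }j\ge\tfrac32,\qquad
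d_{1/2}^+=0,\qquad d_{1/2}^-=2 .
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{corollary}
\label{cor:lower}
In a matched medium, every loop function $v$ satisfies
\[
\|[F,v(M)]\|\ge\|[F,v(\curl_\eps)]\|\ge2\inf|1+v| .
\]
\end{corollary}

\begin{proof}
The first inequality follows from \eqref{eq:split}. Put $U:=1+v(\curl_\eps)$, so
that $\|U^{-1}\|^{-1}\ge\inf|1+v|$. We have
\[
\Pi U\Pi+(1-\Pi)U(1-\Pi)=U-\tfrac12F[F,U].
\]
If the second inequality failed, the right-hand side would be invertible. Then
$\Pi U\Pi$ would be invertible on the range of $\Pi$, so $S_\eps$ would be
invertible. This contradicts Theorem~\ref{thm:index}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
(a) By Corollary~\ref{cor:lower}, $v(\curl_\eps)\ne0$ for every loop function
$v$. So the spectrum of $\curl_\eps$ meets every open interval in $(0,\infty)$,
and hence contains $[0,\infty)$. Now use \eqref{eq:split}.

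(b) Let $A:=\eps^{-1/2}\curl\,\mu^{-1}\curl\,\eps^{-1/2}$ be the first diagonal
block of $M^2$. By Theorem~\ref{thm:basic}(a) it has no spectrum in
$(\lambda_1^2,\lambda_2^2)$. The operator $A':=a^{-1}\curl_\eps^2$ has the same
form domain as $A$, and $A\le A'\le(b/a)A$ in the sense of forms.

Suppose that there is a number $s$ with $(b/a)\lambda_1^2<s<\lambda_2^2$. Split a
vector $f$ in the domain of $A'$ as $f_-+f_+$, according to the spectral
subspaces of $A$ below and above the gap. Denoting quadratic forms by square
brackets, we get
\begin{align*}
\operatorname{Re}\langle(A'-s)f,f_+-f_-\rangle
&=(A'-s)[f_+]-(A'-s)[f_-]\\
&\ge(\lambda_2^2-s)\|f_+\|^2+\bigl(s-(b/a)\lambda_1^2\bigr)\|f_-\|^2 .
\end{align*}
Hence $\|(A'-s)f\|\ge c\|f\|$, and $s$ is not in the spectrum of $A'$. But that
spectrum is $[0,\infty)$ by the proof of (a).
\end{proof}

\section{Lower bounds on transport}
\label{sec:transport}

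\subsection{The basic inequality}

Fix a frequency filter $\varphi$. For dyadic cubes $Q$, $Q'$ put
\begin{equation}
\label{eq:q}
q_T(Q,Q'):=\E\,\frac1T\int_0^T\|\one_{Q'}e^{-itM}\varphi(M)\one_Q\|_2^2\,\dr t
=\sum_{x\in Q,\ y\in Q'}\E\,w_T(x,y),
\end{equation}
where $x$ and $y$ run over lattice points.

\begin{proposition}
\label{prop:basic}
There exist $C,c>0$ and $T_0\ge1$, depending only on $\Lambda$ and $\varphi$,
such that every random medium satisfies
\begin{equation}
\label{eq:basic}
T^{1/4}\le C\sum_L\Bigl(\sum_{(Q,Q')\in\WW_L}\theta_Q^4\,q_T(Q,Q')\Bigr)^{1/4}
\qquad\text{if}\quad T\ge T_0,\quad\delta T\le c .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: loop functions adapted to the time $T$.}
There is a function
\[
u(s)=\int_{-1}^1k(t)\,e^{-ist}\,\dr t,\qquad k\in C_c^\infty(-1,1),
\]
such that $|1+u|\ge3/4$ on $\R$ and $1+u$ has winding number one. To construct
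it, take a loop function $u_0$ with $|1+u_0|=1$. Cut off its Fourier transform
smoothly, so far out that $u_0$ changes by at most $1/4$ in the uniform norm.
Then rescale the variable.

Let $I$ be a compact interval of positive length on which $\varphi$ has no zeros.
For $\lambda\in I$ and $T\ge1$ put
\[
v_\lambda(s):=u(T(s-\lambda))\,\frac{\varphi(s)}{\varphi(\lambda)} .
\]
Then
\[
|v_\lambda(s)-u(T(s-\lambda))|\le C|s-\lambda|\,|u(T(s-\lambda))|\le C/T .
\]
So for $T\ge T_0$ each $v_\lambda$ is a loop function with
$|1+v_\lambda|\ge1/2$. Moreover, $|v_\lambda|\le C$ and
$\|v_\lambda^{(l)}\|_{L^1}\le CT^{l-1}$ for $l=0,1,2,3$.

\medskip
\textbf{Step 2: the lower bound.}
Let $M_0$ be the operator of the matched medium $(\eps,\eps)$.
Corollary~\ref{cor:lower} gives $\|[F,v_\lambda(M_0)]\|\ge1$.
Theorem~\ref{thm:basic}(d) gives
$\|v_\lambda(M)-v_\lambda(M_0)\|\le C\delta T\le1/4$, provided $c$ is small
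enough. Hence, almost surely and for all $\lambda\in I$,
\begin{equation}
\label{eq:half}
\|[F,v_\lambda(M)]\|_4\ge\|[F,v_\lambda(M)]\|\ge\tfrac12 .
\end{equation}

\medskip
\textbf{Step 3: averaging over frequencies.}
We have
\[
\varphi(\lambda)\,\one_{Q'}v_\lambda(M)\one_Q
=\int_{-1}^1e^{iT\lambda t}\,k(t)\,\one_{Q'}e^{-iTtM}\varphi(M)\one_Q\,\dr t .
\]
Apply Plancherel's theorem for functions with values in the Hilbert--Schmidt
class, and use Theorem~\ref{thm:basic}(a) for negative times. This gives
\begin{equation}
\label{eq:plancherel}
\E\int_I\|\one_{Q'}v_\lambda(M)\one_Q\|_2^2\,\dr\lambda\le\frac CT\,q_T(Q,Q').
\end{equation}
Now insert \eqref{eq:half} into \eqref{eq:commutator} with $A=v_\lambda(M)$, and
take the $L^4$ norm over the product of $I$ and the probability space.
Minkowski's inequality and \eqref{eq:plancherel} yield \eqref{eq:basic}.
\end{proof}

Write $q_T(L)$ for the supremum of $q_T(Q,Q')$ over $\WW_L$. By
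Theorem~\ref{thm:basic}(b),
\begin{equation}
\label{eq:trivial}
q_T(L)\le CL^3 .
\end{equation}
By Theorem~\ref{thm:basic}(c), $q_T(L)\le CL^{-1}$ when $L\ge2\Lambda T$. So these
scales and the scale $L=1$ contribute a bounded amount to \eqref{eq:basic}. In
view of \eqref{eq:weights},
\begin{equation}
\label{eq:basic2}
T^{1/4}\le C+C\sum_{2\le L\le2\Lambda T}q_T(L)^{1/4}
\qquad\text{if}\quad T\ge T_0,\quad\delta T\le c .
\end{equation}

\subsection{Moments of order greater than two}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
For $L\ge2$ the cubes of a pair in $\WW_L$ are at distance at least $L$. Hence
\begin{equation}
\label{eq:chebyshev}
q_T(L)\le L^{3-p}\,\mom_p(T).
\end{equation}
If $2<p<3$, then \eqref{eq:basic2} and \eqref{eq:chebyshev} give
\[
T^{1/4}\le C+C\bigl(T^{3-p}\mom_p(T)\bigr)^{1/4}.
\]
If $p>3$, put $\ell:=\mom_p(T)^{1/p}$. Use \eqref{eq:trivial} for $L\le\ell$ and
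\eqref{eq:chebyshev} for $L>\ell$. Both sums are geometric, and we obtain
\[
T^{1/4}\le C+C\ell^{3/4}.
\]
In either case \eqref{eq:main} follows after increasing $T_0$ and decreasing $c$.
\end{proof}

\subsection{The mean square displacement}

For $p=2$ the preceding argument only shows that $\mom_2$ is bounded away from
zero. We gain the missing factor by showing that, if $\mom_2$ does not tend to
infinity, then $q_T(L)=o(L)$ uniformly in $T$.

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Suppose that $\mom_2(T_i)$ is bounded along a sequence $T_i\to\infty$.

\medskip
\textbf{Step 1: the filter sees only point spectrum.}
Let $E_\lambda$ be the orthogonal projection onto $\ker(M-\lambda)$, and let
$E_{\mathrm{pp}}:=\sum_\lambda E_\lambda$. For a compact operator $K$ and
$f\in\HH$, Wiener's theorem gives
\[
\lim_{T\to\infty}\frac1T\int_0^T\|Ke^{-itM}f\|^2\,\dr t
=\sum_\lambda\|KE_\lambda f\|^2 .
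\]
Take $K=\chi_y\psi(M)$, where $\psi\in C_c^\infty(0,\infty)$ equals $1$ on the
support of $\varphi$. Take $f=\varphi(M)\chi_xe$ and sum over the vectors $e$ of
an orthonormal basis. Theorem~\ref{thm:basic}(b) and dominated convergence give
\[
\lim_{T\to\infty}w_T(x,y)=w_\infty(x,y)
:=\sum_\lambda\varphi(\lambda)^2\|\chi_yE_\lambda\chi_x\|_2^2 .
\]

By stationarity, $m_T(n):=\E\,w_T(x,x+n)$ does not depend on $x$, for
$0<T\le\infty$. Since $w_T\le C$, we have $m_T(n)\to m_\infty(n)$. Fatou's lemma
gives
\begin{equation}
\label{eq:finite}
\sum_n|n|^2m_\infty(n)<\infty .
\end{equation}
The bound on $\mom_2(T_i)$ also makes the sequence $m_{T_i}$ tight, so that
\[
\E\|\varphi(M)E_{\mathrm{pp}}\chi_x\|_2^2=\sum_nm_\infty(n)
=\lim_{i\to\infty}\sum_nm_{T_i}(n)=\E\|\varphi(M)\chi_x\|_2^2 .
\]
Hence, almost surely, $\varphi(M)(1-E_{\mathrm{pp}})\chi_x=0$ for all $x$.
Therefore
\begin{equation}
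\label{eq:pp}
e^{-itM}\varphi(M)=\sum_\lambda e^{-it\lambda}\varphi(\lambda)E_\lambda .
\end{equation}

\medskip
\textbf{Step 2: a bound uniform in time.}
Let $(Q,Q')\in\WW_L$ with $L\ge2$. Let $X$ be the union of the cubes $z+[0,1)^3$
such that $z\in\Z^3$ is at distance less than $L/2$ from $Q\cap\Z^3$, and let
$Y:=\R^3\setminus X$. The lattice points of $Y$ are at distance at least $L/2$
from those of $Q$. The lattice points of $X$ are at distance at least $L/2$ from
those of $Q'$.

Substitute $E_\lambda=E_\lambda\one_YE_\lambda+E_\lambda\one_XE_\lambda$ into
\eqref{eq:pp}. The ranges of the $E_\lambda$ are mutually orthogonal, so
\[
\Bigl\|\sum_\lambda e^{-it\lambda}\varphi(\lambda)
E_\lambda\one_YE_\lambda\one_Q\Bigr\|_2^2
\le\sum_\lambda\varphi(\lambda)^2\|\one_YE_\lambda\one_Q\|_2^2 .
\]
The terms containing $\one_X$ are treated in the same way after taking adjoints.
Thus, for all $t$,
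\[
\|\one_{Q'}e^{-itM}\varphi(M)\one_Q\|_2^2
\le2\sum_\lambda\varphi(\lambda)^2
\bigl(\|\one_YE_\lambda\one_Q\|_2^2+\|\one_XE_\lambda\one_{Q'}\|_2^2\bigr).
\]
Taking expectations, we find that for all $T$
\[
q_T(L)\le4L^3\sum_{|n|\ge L/2}m_\infty(n)\le16\,L\,\beta(L),\qquad
\beta(L):=\sum_{|n|\ge L/2}|n|^2m_\infty(n).
\]
By \eqref{eq:finite}, $\beta(L)\to0$ as $L\to\infty$. The sum over dyadic $L$ in
\eqref{eq:basic2} is therefore $o(T^{1/4})$, a contradiction.
\end{proof}

\subsection{Individual media}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Assume \eqref{eq:semi}. In this proof constants may depend on the medium. Let
$(Q,Q')\in\WW_L$. For $x\in Q$ we have $\langle x\rangle\le CL/\theta_Q$, so
\[
q_T(Q,Q')\le C_N\,\theta_Q^{-2\alpha}L^{-N}\qquad\text{for all }N\text{ and }T.
\]
Choose $s\in(0,1)$ with $2\alpha s\le1/2$. Take the geometric mean of this bound
and \eqref{eq:trivial}, with weights $s$ and $1-s$. For $N$ large enough we get
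$q_T(Q,Q')\le C\theta_Q^{-1/2}L^{-1}$. By \eqref{eq:weights} with exponent $7/2$,
the right-hand side of \eqref{eq:basic} is then bounded in $T$, a contradiction.
\end{proof}

\section{Remaining challenges}
\label{sec:challenges}

\textbf{Unmatched media.}
When the impedance varies, the two summands in \eqref{eq:split} are coupled and
Theorem~\ref{thm:index} no longer applies. Some restriction on $\delta$ in
Theorem~\ref{thm:moments} is necessary, since unmatched media can have gaps
\cite{filonov}. Delocalisation for weakly disordered media with
$\mu=\operatorname{I}$, beyond times of order $1/\delta$, will need a different
argument.

\medskip
\noindent\textbf{Spectral type.}
Inequality \eqref{eq:basic2} can be satisfied by a fraction of order $T^{-2}$ of
the energy travelling a distance of order $T$. So it cannot by itself exclude
point spectrum with slowly decaying eigenfunctions. The proof of
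Theorem~\ref{thm:second} shows only that, if a stationary matched medium has pure
point spectrum on the support of $\varphi$, then the sum in \eqref{eq:finite}
diverges. We do not know whether the random chessboard has continuous spectrum,
or whether its transport is diffusive.

\appendix

\section{Basic properties of the Maxwell operator}
\label{app}

Here we prove Theorem~\ref{thm:basic}.

\subsection{Symmetries}

The matrix $\operatorname{diag}(\operatorname{I},-\operatorname{I})$ anticommutes
with $M$, so the spectrum is symmetric. The antiunitary map
$(\Psi_1,\Psi_2)\mapsto(\overline{\Psi_1},-\overline{\Psi_2})$ commutes with $M$
and with every $\chi_x$. For real $v$ it conjugates $e^{-itM}v(M)$ to
$e^{itM}v(M)$. This proves (a).

\subsection{Finite speed of propagation}

Let $h$ be a bounded real Lipschitz function. Multiplication by $e^{\pm h}$
preserves the domain of $M$, and $e^hMe^{-h}-M$ is a multiplication operator of
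norm at most $\Lambda\|\nabla h\|_{L^\infty}$. Therefore
\[
\|e^he^{-itM}e^{-h}\|\le e^{\Lambda|t|\,\|\nabla h\|_{L^\infty}} .
\]
Given sets $X$ and $Y$, take $h=s\min\{\dist(\cdot,X),\dist(X,Y)\}$ and let
$s\to\infty$. This shows that $\one_Ye^{-itM}\one_X=0$ if
$\dist(X,Y)>\Lambda|t|$. Writing $v$ as a Fourier integral, we deduce the
operator norm bound
\begin{equation}
\label{eq:decay}
\|\chi_ye^{-itM}v(M)\chi_x\|\le C_N\langle x-y\rangle^{-N}
\qquad\text{if}\quad|x-y|\ge2\Lambda|t| .
\end{equation}

\subsection{Hilbert--Schmidt bounds}

Choose a real $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on the support of $v$,
and put $\psi_1(\lambda):=\psi(\lambda)/\lambda$. For $g\in\HH$ define
\[
f:=\psi(M)g,\qquad e:=W^{-1/2}f,\qquad b:=W^{-1/2}\psi_1(M)g .
\]
Then $Rb=We$, and the norms of $e$, $Re$, $b$ and $Rb$ are at most $C\|g\|$. Let
$b_0$ be the orthogonal projection of $b$ onto the pairs of divergence-free
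fields. The Fourier transform shows that $Rb_0=Rb$ and $\|\nabla b_0\|=\|Rb\|$.

Let $Q$ be the cube of side $3$ concentric with $x+[0,1)^3$. Choose a smooth
$\eta$ supported in $Q$ with $\chi_x\le\eta\le1$ and $|\nabla\eta|\le C$. Then
\[
\|\chi_xf\|^2\le\langle We,\eta e\rangle=\langle b_0,R(\eta e)\rangle
\le C\|b_0\|_{L^2(Q)}\|g\| .
\]
Divide $Q$ into $n^3$ congruent cubes. The vectors $g$ for which $b_0$ has zero
mean on each of them form a subspace of codimension at most $6n^3$. On this
subspace the Poincar\'e inequality gives $\|b_0\|_{L^2(Q)}\le C\|g\|/n$, and
hence $\|\chi_xf\|\le Cn^{-1/2}\|g\|$. So the $k$th singular value of
$\chi_x\psi(M)$ is at most $Ck^{-1/6}$, and $\|\chi_x\psi(M)\|_7\le C$.

The inequality $\|A\|_8^8\le\|A\|\,\|A\|_7^7$, together with \eqref{eq:decay} for
$\psi$ at $t=0$, gives
\[
\|\chi_y\psi(M)\chi_x\|_8\le C_N\langle x-y\rangle^{-N}.
\]
Insert $1=\sum_z\chi_z$ between the eight factors of $\psi(M)^8$. H\"older's
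inequality for Schatten norms yields
\[
\|\psi(M)^4\chi_x\|_2^2=\|\chi_x\psi(M)^8\chi_x\|_1\le C .
\]
Since $v=v\psi^4$, this proves (b).

Since $v=\psi^4v\psi^4$, it also shows that $A:=\chi_ye^{-itM}v(M)\chi_x$
satisfies $\|A\|_1\le C$. Now (c) follows from $\|A\|_2^2\le\|A\|\,\|A\|_1$ and
\eqref{eq:decay}.

\subsection{Dependence on the medium}

We have $(M-i)^{-1}=W^{1/2}(R-iW)^{-1}W^{1/2}$, so that
$\|(R-iW)^{-1}\|\le\Lambda$. Furthermore,
\begin{equation}
\label{eq:resolvent}
(R-iW)^{-1}-(R-iW')^{-1}=i\,(R-iW)^{-1}(W-W')(R-iW')^{-1}.
\end{equation}
The square root is Lipschitz on the matrices between $\Lambda^{-1}$ and
$\Lambda$. Hence the Cayley transforms $U:=(M+i)(M-i)^{-1}$ and
$U':=(M'+i)(M'-i)^{-1}$ satisfy $\|U-U'\|\le C\|W-W'\|_{L^\infty}$.

Regard $v$ as a smooth function of $(\lambda+i)/(\lambda-i)$ on the unit circle,
with Fourier coefficients $c_n$. The hypotheses of (d) give
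\[
|c_n|\le CK\min\{T^{-1},\,T^2|n|^{-3}\},\qquad\text{so}\qquad
\sum_n|n|\,|c_n|\le CKT .
\]
Since $v(M)=\sum_nc_nU^n$ and $\|U^n-(U')^n\|\le|n|\,\|U-U'\|$, this proves (d).

Finally, \eqref{eq:resolvent} shows that $M$ depends continuously on
$W\in L^1_{\mathrm{loc}}$ in the strong resolvent sense. This ensures that the
random quantities in this paper are measurable.

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{anderson}
P.~W.~Anderson, The question of classical localization: a theory of white paint?,
{\it Phil. Mag. B} {\bf 52} (1985) 505--509.

\bibitem{ass}
J.~E.~Avron, R.~Seiler and B.~Simon, Charge deficiency, charge transport and
comparison of dimensions, {\it Comm. Math. Phys.} {\bf 159} (1994) 399--422.

\bibitem{bes}
J.~Bellissard, A.~van Elst and H.~Schulz-Baldes, The noncommutative geometry of
the quantum Hall effect, {\it J. Math. Phys.} {\bf 35} (1994) 5373--5451.

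\bibitem{birula}
I.~Bialynicki-Birula, Photon wave function, {\it Progress in Optics} {\bf 36}
(1996) 245--294.

\bibitem{obstructions}
M.~Capoferri, G.~Rozenblum, N.~Saveliev and D.~Vassiliev, Topological
obstructions to the diagonalisation of pseudodifferential systems,
{\it Proc. Amer. Math. Soc. Ser. B} {\bf 9} (2022) 472--486.

\bibitem{cv}
M.~Capoferri and D.~Vassiliev, Beyond the Hodge Theorem: curl and asymmetric
pseudodifferential projections, arXiv preprint (2023).

\bibitem{fernandez}
I.~Fernandez-Corbaton et al., Electromagnetic duality symmetry and helicity
conservation for the macroscopic Maxwell's equations, {\it Phys. Rev. Lett.}
{\bf 111} (2013) 060401.

\bibitem{figotin-klein}
A.~Figotin and A.~Klein, Localization of classical waves II: electromagnetic
waves, {\it Comm. Math. Phys.} {\bf 184} (1997) 411--441.

\bibitem{filonov}
N.~Filonov, Gaps in the spectrum of the Maxwell operator with periodic
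coefficients, {\it Comm. Math. Phys.} {\bf 240} (2003) 161--170.

\bibitem{gks}
F.~Germinet, A.~Klein and J.~H.~Schenker, Dynamical delocalization in random
Landau Hamiltonians, {\it Ann. of Math.} {\bf 166} (2007) 215--244.

\bibitem{guarneri}
I.~Guarneri, Spectral properties of quantum diffusion on discrete lattices,
{\it Europhys. Lett.} {\bf 10} (1989) 95--100.

\bibitem{john}
S.~John, Strong localization of photons in certain disordered dielectric
superlattices, {\it Phys. Rev. Lett.} {\bf 58} (1987) 2486--2489.

\bibitem{klein-koines1}
A.~Klein and A.~Koines, A general framework for localization of classical waves:
I. Inhomogeneous media and defect eigenmodes, {\it Math. Phys. Anal. Geom.}
{\bf 4} (2001) 97--130.

\bibitem{klein-koines2}
A.~Klein and A.~Koines, A general framework for localization of classical waves:
II. Random media, {\it Math. Phys. Anal. Geom.} {\bf 7} (2004) 151--185.

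\bibitem{kuchment}
P.~Kuchment, The mathematics of photonic crystals, in: {\it Mathematical Modeling
in Optical Science}, SIAM, Philadelphia, 2001, 207--272.

\bibitem{last}
Y.~Last, Quantum dynamics and decompositions of singular continuous spectra,
{\it J. Funct. Anal.} {\bf 142} (1996) 406--445.

\bibitem{lerner}
N.~Lerner and F.~Vigneron, On some properties of the curl operator and their
consequences for the Navier--Stokes system, {\it Comm. Math. Research} {\bf 38}
(2022) 449--497.

\bibitem{nomura}
K.~Nomura, M.~Koshino and S.~Ryu, Topological delocalization of two-dimensional
massless Dirac fermions, {\it Phys. Rev. Lett.} {\bf 99} (2007) 146806.

\bibitem{psb1}
E.~Prodan and H.~Schulz-Baldes, Non-commutative odd Chern numbers and topological
phases of disordered chiral systems, {\it J. Funct. Anal.} {\bf 271} (2016)
1150--1176.

\bibitem{psb2}
E.~Prodan and H.~Schulz-Baldes, {\it Bulk and Boundary Invariants for Complex
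Topological Insulators}, Springer, 2016.

\bibitem{roe}
J.~Roe, {\it Index Theory, Coarse Geometry, and Topology of Manifolds}, CBMS
Regional Conference Series in Mathematics {\bf 90}, Amer. Math. Soc., 1996.

\bibitem{skipetrov-page}
S.~E.~Skipetrov and J.~H.~Page, Red light for Anderson localization,
{\it New J. Phys.} {\bf 18} (2016) 021001.

\bibitem{skipetrov-sokolov}
S.~E.~Skipetrov and I.~M.~Sokolov, Absence of Anderson localization of light in a
random ensemble of point scatterers, {\it Phys. Rev. Lett.} {\bf 112} (2014)
023905.

\bibitem{vorobets}
M.~Vorobets, On the Bethe--Sommerfeld conjecture for certain periodic Maxwell
operators, {\it J. Math. Anal. Appl.} {\bf 377} (2011) 370--383.

\bibitem{yamilov}
A.~Yamilov et al., Anderson localization of electromagnetic waves in three
dimensions, {\it Nature Physics} {\bf 19} (2023) 1308--1313.

\end{thebibliography}

\end{document}
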